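\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\im}{\mathrm i}\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}\newcommand{\fe}{\mathfrak e}\newcommand{\fm}{\mathfrak m}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Kinetic and diffusive limits of nonlinear quantum walks}
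\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the translation invariant quantum walk on $\Z$ with Kerr nonlinearity, at an intensity of order one per site. The dynamics is deterministic and symplectic; only the initial data are random. We prove that, as the coin angle $\theta$ tends to $0$ with the nonlinearity fixed, the law of the walker follows an irreversible Fokker--Planck system and the mean intensities follow the telegraph equation. The error is $O(\theta^{1/5})$ up to time $\theta^{-2-\kappa}$, which exceeds the kinetic time by a power of $\theta$. As a consequence, we obtain thermalization of the one-site distribution, the heat equation and Fourier's law in a single scaling limit.
\end{abstract}

\section{Introduction}
Nonlinear quantum walks (NLQWs) began with the optical Galton board of \cite{NPR07}, in which each component of the walker acquires a Kerr phase at every step. Maeda and Suzuki \cite{MS} proved that NLQWs with smooth data converge to nonlinear Dirac equations, and Li, Zhang and Zhao \cite{LZZ} have treated related splitting schemes in $L^2$. In these results the intensity per site tends to zero, and the limit is again a reversible wave equation.

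At positive intensity and for long times, a different behavior is expected. Di Molfetta, Debbasch and Brachet \cite{DDB} found numerically that the optical Galton board thermalizes. Thermalization has since been observed in fiber loops \cite{Mu}, and recent simulations show relaxation to equipartition of the intensity \cite{Mo}. We know of no proof of such behavior for an NLQW.

In this paper we determine the continuous limit at positive intensity for small coin angle $\theta$. Roughly speaking, if the initial values are independent and have uniform phases, then the two components $u_\pm$ of the walker satisfy
\[
\E|u_\pm(t,x)|^2=\rho_\pm(\theta^2t,\theta^2x)+O(\theta^{1/5}),\qquad
(\partial_\tau\pm\partial_y)\rho_\pm=\rho_\mp-\rho_\pm ,
\]
for $t\le\theta^{-2-\kappa}$. Thus the nonlinearity, without any noise, turns the quantum walk into a classical random walk.

Subsections \ref{s:walk} and \ref{s:kin} describe the walk and the limit equations, and Subsection \ref{s:main} states the results. Section \ref{s:pre} constructs a Fourier weight, which is used in Section \ref{s:cyl} to prove a mixing estimate. Section \ref{s:osc} applies this estimate to one forced oscillator. The main results are proved in Section \ref{s:proof}.

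\subsection{Nonlinear quantum walks}\label{s:walk}
Fix $\lambda\in\R\setminus\{0\}$ and set
\[
K(z):=e^{-\im\lambda|z|^2}z,\qquad c:=\cos\theta,\qquad s:=\sin\theta .
\]
\begin{definition}
The walker $u=(u_+,u_-):\Z_{\ge0}\times\Z\to\C^2$ is determined from $u(0,\cdot)$ by
\begin{equation}\label{walk}
u_\pm(t+1,x\pm1)=cK(u_\pm(t,x))+\im sK(u_\mp(t,x)).
\end{equation}
\end{definition}
One step consists of the Kerr coin, the checkerboard coin $e^{\im\theta\sigma_1}$ and the shift. Both coins are symplectic and preserve $|u_+|^2+|u_-|^2$. Hence independent centered complex Gaussians of a common variance form an invariant measure.

\begin{example}[The Dirac regime]
For $\delta=\theta$, the function $\delta^{-1/2}u(t,\cdot/\delta)$ is an NLQW on $\delta\Z$ of the kind considered in \cite{MS}, with two nonlinear coins. The Dirac limit concerns slowly varying data with $|u|^2=O(\theta)$ and $O(\theta^{-1})$ steps. We take $|u|^2$ of order one and more than $\theta^{-2}$ steps.
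\end{example}
\begin{example}[Fiber loops]
Equation \eqref{walk} is the model of \cite{Mo} for pulses in two coupled fiber loops, without phase modulation. There $s$ is the reflection coefficient of the coupler.
\end{example}

\begin{definition}\label{d:data}
Let $f^0_\pm(y,\cdot)$, $y\in\R$, be radial $C^1$ probability densities on $\C$, and set $\rho^0_\pm(y):=\int|z|^2f^0_\pm(y,z)\,dz$. We call $f^0_\pm$ \emph{admissible} with constant $C_0$ if
\[
|f^0_\pm|+|\nabla_zf^0_\pm|\le C_0e^{-|z|^2/C_0},\qquad \|\rho^0_\pm\|_{C^2(\R)}\le C_0 .
\]
The associated initial values $u_\pm(0,x)$, $x\in\Z$, are independent, with densities $f^0_\pm(\theta^2x,\cdot)$.
\end{definition}
The data need not be small, Gaussian or close to equilibrium.

\subsection{Kinetic equations in $1+1$ space-time}\label{s:kin}
The limit is the following system for densities $f_\pm(\tau,y,z)$ with initial values $f^0_\pm$:
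\begin{equation}\label{kin}
(\partial_\tau\pm\partial_y)f_\pm=\tfrac12\operatorname{div}_z(zf_\pm)+\tfrac14\rho_\mp\Delta_zf_\pm,\qquad \rho_\pm:=\int|z|^2f_\pm\,dz .
\end{equation}
Its second moments solve the Goldstein--Kac telegraph system
\begin{equation}\label{tel}
(\partial_\tau\pm\partial_y)\rho_\pm=\rho_\mp-\rho_\pm .
\end{equation}
Since $f^0_\pm\le C_0$, the functions $\rho^0_\pm$ have a positive lower bound. By the maximum principle, $\rho_\pm$ keep this bound, and their derivatives up to order two are bounded uniformly in $\tau\ge0$. Once \eqref{tel} is solved, \eqref{kin} is an Ornstein--Uhlenbeck equation on each characteristic. Its solution $f_\pm(\tau,y,\cdot)$ is the law of
\begin{equation}\label{OU}
e^{-\tau/2}Z+\big(\rho_\pm(\tau,y)-e^{-\tau}\rho^0_\pm(y\mp\tau)\big)^{1/2}\cN .
\end{equation}
Here $Z$ has density $f^0_\pm(y\mp\tau,\cdot)$. Throughout, $\cN$ is an independent rotation invariant complex Gaussian with $\E|\cN|^2=1$.

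\begin{remark}
System \eqref{kin} has an H-theorem. For $h_\pm=-\int f_\pm\log f_\pm\,dz$, the Cram\'er--Rao inequality gives
\[
\partial_\tau(h_++h_-)+\partial_y(h_+-h_-)\ge\rho_-/\rho_++\rho_+/\rho_--2\ge0 .
\]
\end{remark}

\subsection{Main results}\label{s:main}
We write $\ip{z}=(1+|z|^2)^{1/2}$ and $\ip{f,\psi}=\int f\psi\,dz$, and we fix $\kappa:=1/20000$.

\begin{theorem}\label{thm}
Let $\lambda\ne0$, $C_0>0$ and $q\ge0$. There exist $\theta_0,C>0$ such that the following holds for $0<\theta\le\theta_0$, for all admissible data with constant $C_0$, and for all $\psi\in C^3(\C)$ with $|\nabla^j\psi(z)|\le\ip{z}^q$ $(0\le j\le3)$. For $0\le t\le\theta^{-2-\kappa}$ and $x\in\Z$, set
\[
\Delta_\pm(t,x):=\psi(u_\pm(t,x))-\ip{f_\pm(\theta^2t,\theta^2x,\cdot),\psi}.
\]
Then
\begin{equation}\label{main1}
|\E\Delta_\pm(t,x)|\le C\theta^{1/5},
\end{equation}
and, for every finitely supported $\chi:\Z\to\R$,
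\begin{equation}\label{main2}
\E\Big|\sum_x\chi(x)\Delta_\pm(t,x)\Big|^2\le C\big(\theta^{2/5}\|\chi\|_{l^1}^2+\|\chi\|_{l^2}^2\big).
\end{equation}
\end{theorem}

By \eqref{main2}, the kinetic system also describes spatial averages of a single realization. The time interval is long enough to contain a diffusive limit.

\begin{corollary}\label{cor}
Fix admissible $f^0_\pm$, and let $\Theta$ be the bounded solution of
\[
\partial_\tau\Theta=\tfrac12\partial_y^2\Theta,\qquad \Theta(0,\cdot)=\tfrac12(\rho^0_++\rho^0_-).
\]
Let $\theta\to0$ and $L\to\infty$ with $L\le\theta^{-\kappa/3}$. Put $\delta=\theta^2/L$, and let the $u_\pm(0,x)$ be independent with densities $f^0_\pm(\delta x,\cdot)$. Fix $\tau>0$, $y\in\R$, and set $t=\lfloor\tau L^2\theta^{-2}\rfloor$, $x=\lfloor y/\delta\rfloor$. Then:
\begin{enumerate}
\item[(i)] (Thermalization) $u_\pm(t,x)$ converges in law to $\Theta(\tau,y)^{1/2}\cN$.
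\item[(ii)] (Heat equation) For $\chi\in C_c(\R)$, $\ \delta\sum_{x'}\chi(\delta x')|u_\pm(t,x')|^2\to\int\chi\,\Theta(\tau,\cdot)$ in mean square.
\item[(iii)] (Fourier's law) $L\,\E\big(|u_+(t,x)|^2-|u_-(t,x)|^2\big)\to-\partial_y\Theta(\tau,y)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The assumption $\lambda\neq0$ is essential. For $\lambda=0$ the group velocity is $\pm1+o(1)$ outside a set of quasi-momenta of measure $o(1)$, and the mean intensities are transported freely on the scale $\theta^{-2}$. The Dirac and telegraph equations are known to be related by analytic continuation \cite{GJKS}; here they are two limits of one dynamics. We have not optimized the exponents, and we prove nothing about $t\to\infty$ at fixed $\theta$.
\end{remark}

Kinetic equations have been derived for arbitrary fixed multiples of the kinetic time for the nonlinear Schr\"odinger equation in dimension at least three \cite{DH} and for hard spheres \cite{DHM}. For the one-dimensional FPUT chain, the derivation reaches the power $2/3$ of the kinetic time \cite{VW,GLM}. Those limits involve weak nonlinearity or low density. Ours is a weak coupling limit of strongly anharmonic oscillators. Limits of this type were obtained for finite systems by Liverani and Olla \cite{LO}, who add noise, and by Dolgopyat and Liverani \cite{DL}, whose uncoupled systems are chaotic. The derivations of the heat equation from deterministic dynamics in \cite{BK,CLO} also rely on chaotic variables built into the model. In \eqref{walk} there is no noise, the uncoupled system is integrable, and the chaos is created by the coupling. The range $t\le\theta^{-2-\kappa}$ is analogous to that of \cite{ESY} for the linear random Schr\"odinger equation.

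The proof uses the fact that a right mover and a left mover meet only once. Just before they meet, they are independent if we condition on all the data except their own two initial values. The interference term in their exchange of intensity is therefore $\theta$ times a product of two conditional means. It is negligible against $\theta^2$ if both means are $o(\theta^{1/2})$. We show that an oscillator whose forcing has conditional mean at most $\theta^{5/8}$ has itself a smaller conditional mean, with overwhelming probability. This closes an induction over the light cone.

For the mixing estimate we borrow from Bedrossian, Flynn and Punshon-Smith \cite{BFP} the idea of using a Lyapunov function of the linearized dynamics as the symbol of a negative Sobolev norm. The relevant rate $\theta^{2/3}$ is that of the Lyapunov exponent of a weakly forced oscillator \cite{BG}. Here the estimate must hold uniformly as $\theta\to0$, for a forcing that is merely adapted, and in the presence of modes that do not mix at that rate. We also use a Kato-type smoothing argument and Lindeberg's replacement method.

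\section{Preliminary}\label{s:pre}
By rescaling $u$, and replacing $(u_+,u_-)$ by $(\bar u_+,-\bar u_-)$ if $\lambda<0$, we may assume $\lambda=1$. From now on $\theta$ is sufficiently small, and
\[
\ep:=\theta^{1/1000},\quad T:=\theta^{-\kappa}=\ep^{-1/20},\quad N:=\lfloor T\theta^{-2}\rfloor,\quad R:=(\log\theta)^2,\quad \fe:=\exp(-\ep^{-1/16}).
\]
\emph{The notations $a\lesssim b$ and $a=O(b)$ allow a factor $C|\log\theta|^C$.} In particular $R\lesssim1$. The letters $C$, $c_0$ and the relation $\sim$ involve no logarithms. Constants may depend on $C_0$, $q$, the number of derivatives taken and an arbitrary exponent $p\ge4$. We write $O(\theta^\infty)$ for a quantity that is $O(\theta^j)$ for every $j$.

For a random variable $b$ in a Hilbert space, $\|b\|_p:=(\E\|b\|^p)^{1/p}$. Given a filtration $(\cG_n)$, we write $\E_n=\E[\,\cdot\,|\cG_n]$. Burkholder's inequality \cite{Bu} states that $\|\sum d_n\|_p\le C_p\|(\sum\|d_n\|^2)^{1/2}\|_p$ for Hilbert space valued martingale differences and $p\ge2$. Hence, if $b_n$ is $\cG_{n+1}$-measurable,
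\begin{equation}\label{burk}
\Big\|\sum b_n\Big\|_p\le C\Big(\sum\|b_n\|_p^2\Big)^{1/2}+\sum\|\E_nb_n\|_p .
\end{equation}

For functions of $v=(k,\eta)\in\R^2$, set
\[
\cL:=k\partial_\eta+2\eta^2\Delta_k,\qquad \Delta_kw(k,\eta):=w(k+1,\eta)+w(k-1,\eta)-2w(k,\eta).
\]

\begin{lemma}\label{l:w}
There are $\nu\in(0,1)$, $c_0>0$ and a smooth function $w\sim\ip{v}^{-2\nu}$ with $|\nabla^jw|\le C_j\ip{v}^{-2\nu-j}$ for all $j$, such that
\[
\cL w\le-c_0\min(1,|v|^2)\,w .
\]
\end{lemma}
\begin{proof}
Let $\cL_\infty=k\partial_\eta+2\eta^2\partial_k^2$, $\alpha=k^2+2k\eta$ and $\beta=\alpha+2\eta^2=(k+\eta)^2+\eta^2$. For $v\ne0$,
\[
\cL_\infty\big(\tfrac12\log\beta\big)=\frac\alpha\beta-\frac{2\eta^2\alpha}{\beta^2}=\frac{\alpha^2}{\beta^2},
\qquad \cL_\infty\frac{\alpha^2}{\beta^2}=4\ \text{ on }\{\alpha=0\}.
\]
By homogeneity and compactness, $\Lambda_0=\frac12\log\beta+c_1\alpha^2/\beta^2$ satisfies $\cL_\infty\Lambda_0\ge2c_2>0$ for small $c_1>0$. Since $|(\cL-\cL_\infty)\Lambda_0|\le C|v|^{-2}$ at infinity, $\cL\Lambda_0\ge c_2$ for $|v|\ge R_1$, with some $R_1>2$.

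Choose a smooth convex nondecreasing function $\Xi$ with $\Xi'=1$ near $+\infty$, such that $\Lambda_1=\Xi(\Lambda_0)$ is constant on $|v|\le R_1+2$. Convexity gives $\cL\Lambda_1\ge\Xi'(\Lambda_0)\cL\Lambda_0$ for $|v|\ge R_1$. So $\cL\Lambda_1\ge0$ everywhere, and $\cL\Lambda_1\ge c_2$ for $|v|\ge R_2$, with some $R_2$.

Next, $\cL\alpha=2k^2+4\eta^2$. Take $\chi\in C_c^\infty$ equal to $1$ on $|v|\le R_2+2$. For small $c_3>0$, the function $\Lambda=\Lambda_1+c_3\chi\alpha$ satisfies $\cL\Lambda\ge c_4\min(1,|v|^2)$ with $c_4>0$. Moreover, $\Lambda-\log\ip{v}$ is a symbol of order $0$. Thus $w=e^{-2\nu\Lambda}$ has the required bounds, and
\[
\cL w\le\big(-2\nu\cL\Lambda+C\nu^2\eta^2\ip{v}^{-2}\big)w .
\]
It remains to take $\nu$ small.
\end{proof}

On the cylinder $\R\times(\R/2\pi\Z)\ni(X,\varphi)$ we use the Fourier modes $e^{\im(k\varphi+\eta X)}$. We denote the norms of $L^2$ and $H^{-\nu}$ by $\|\cdot\|$ and $|\cdot|_-$. Let $W$ be the Fourier multiplier with symbol $w$, so that $\ip{h,Wh}\sim|h|_-^2$. For a first order differential operator $A$ with real $C_b^\infty$ coefficients, set $\mathcal D_AB:=A^*B+BA$. Let $[A]$ be the $C^m$ norm of the coefficients, where $m$ is a large fixed integer.

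\begin{lemma}\label{l:comm}
For $j\le3$, $\ \|\mathcal D_{A_1}\cdots\mathcal D_{A_j}W\|_{H^{-\nu}\to H^\nu}\le C[A_1]\cdots[A_j]$. If $[A]\le1$, then $e^{tA}$ and its adjoint are uniformly bounded on $H^\sigma$ for $|t|,|\sigma|\le1$.
\end{lemma}
\begin{proof}
Since $A+A^*$ is a multiplication operator, $\mathcal D_AB=[B,A]+(A+A^*)B$ has the same order as $B$. The first claim follows from the composition and Sobolev continuity theorems for the classes $S^m_{1,0}$ \cite[Section 18.1]{Ho}, applied to symbols periodic in $\varphi$. The second follows from the $L^2$ and $H^1$ energy estimates for transport equations, duality and interpolation.
\end{proof}

\section{Mixing on the cylinder}\label{s:cyl}
Let $\theta\le\gamma\le\ep^6$ and $\ep^{-3}\le\ell\le\theta^{-1}$. Define the shear $SF(X,\varphi):=F(X,\varphi+\gamma X)$ and the real operators
\begin{gather*}
A_n:=\gamma^{1/2}\big(\xi_n\mathcal Y+\bar\xi_n\overline{\mathcal Y}\big)+\gamma\mathcal Z,\quad\text{where}\\
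\mathcal Y:=e^{-\im\varphi}\big((1+a_1)\partial_X+a_2\partial_\varphi+a_3\big),\qquad \mathcal Z:=a_4\partial_X+a_5 .
\end{gather*}
The $a_i$ are deterministic functions of $X$, with $a_4,a_5$ real, such that for all $j\ge0$
\begin{equation}\label{coef}
|\partial_X^ja_1|\lesssim\ep^3\ell^{-j},\qquad |\partial_X^ja_i|\lesssim\ell^{-1-j}\ \ (i=2,3,4),\qquad |\partial_X^ja_5|\lesssim\ell^{-2-j}.
\end{equation}
The variables $\xi_n\in\C$ are $\cG_{n+1}$-measurable and satisfy, almost surely,
\begin{equation}\label{xi}
|\xi_n|\lesssim1,\qquad |\E_n\xi_n|\lesssim\ep^3\gamma^{1/2},\qquad |\E_n\xi_n^2|+\big|\E_n|\xi_n|^2-2\big|\lesssim\ep^3 .
\end{equation}

\begin{proposition}\label{p:cyl}
Let $F_n$, $0\le n\le n_1\le\theta^{-3}$, be real and adapted, with $F_0$ deterministic and independent of $\varphi$. Suppose that, almost surely,
\[
F_{n+1}=e^{A_n}SF_n+\cE_n,\qquad \|F_n\|\le\fe^{-1},\qquad \|\cE_n\|\le\fe^2 .
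\]
Set $G_0:=\|\partial_XF_0\|$ and $m_0:=\max_n\big\|\,\|F_n\|_{L^1}\big\|_p$. If $\Psi\in H^1$ has zero mean in $\varphi$, then
\[
\|\ip{F_n,\Psi}\|_p\lesssim\|\Psi\|_{H^1}\big(\ep^{-3}(G_0+\ell^{-3/2}m_0)+\fe\big).
\]
\end{proposition}

Before the proof, we fix some notation. Let $\Pi$ be the Fourier projection on $\{k=0,\ |\eta|\le\ep\}$, and let $Q=1-\Pi$. Put
\begin{gather*}
g_n:=\Pi F_n,\qquad h_n:=QF_n,\qquad \eta_0:=(\ep\ell)^{-1}\le\ep^2,\qquad \Gamma_n:=\|\partial_Xg_n\|+\eta_0\|g_n\|,\\
G:=\max_n\|\Gamma_n\|_p,\qquad H:=\max_n\big\|\,|h_n|_-\big\|_p .
\end{gather*}
Both $G$ and $H$ are finite. In this section we omit from estimates of norms all \emph{negligible} terms, that is, terms of size at most $\theta^{-C}\fe^2$.

Dropping the index $n$, write $A=A^0+A^1$, where $A^0=\gamma^{1/2}(\xi e^{-\im\varphi}+\bar\xi e^{\im\varphi})\partial_X$. The function $g$ depends only on $X$, and satisfies $\|\partial_X^2g\|\le\ep\Gamma$ and $\ell^{-1}\|g\|\le\ep\Gamma$. Therefore
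\begin{equation}\label{Ag}
\begin{gathered}
\|Ag\|\lesssim\gamma^{1/2}\Gamma,\qquad \|A^1g\|\lesssim\gamma^{1/2}\ep\Gamma,\\
\|AAg\|+\|A^*Ag\|\lesssim\gamma\ep\Gamma,\qquad \|(\E_nA)g\|\lesssim\gamma\ep^3\Gamma .
\end{gathered}
\end{equation}
Let $P$ be a Fourier projection on a subset of $\{|k|\le1,\ |\eta|\le2\mu\}$, where $\eta_0\le\mu\le1$. For $j\le3$ and $B_i\in\{A,A^0,A^1\}$,
\begin{equation}\label{PA}
\|PB_1\cdots B_j\|_{H^{-1}\to L^2}\lesssim(\gamma^{1/2}\mu)^j,\qquad \|P\,\E_nA\|_{H^{-1}\to L^2}\lesssim\gamma\ep^3\mu ,
\end{equation}
and the first bound gains a factor $\ep$ if some $B_i$ is $A^1$. To see this, apply the adjoints to a function in the range of $P$. The modes in $\varphi$ stay bounded. A derivative $\partial_X$ costs $2\mu$ on that function and $\ell^{-1}\le\ep\mu$ on a coefficient.

The first lemma shows that the evolution contracts $H^{-\nu}$ if the slow modes are removed at every step.

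\begin{lemma}\label{l:kill}
If $h=Qh\in L^2$ is $\cG_n$-measurable and $h'=Qe^{A_n}Sh$, then
\[
\E_n\ip{h',Wh'}\le(1-\tfrac12c_0\gamma\ep^2)\ip{h,Wh}.
\]
\end{lemma}
\begin{proof}
Since $Q$ commutes with $W>0$, we may drop $Q$ from $h'$. The $j$-th derivative of $e^{tA^*}We^{tA}$ is $e^{tA^*}(\mathcal D_A^jW)e^{tA}$. We have $[A]\lesssim\gamma^{1/2}\le\ep^3$, $[A^1]\lesssim\gamma^{1/2}\ep^3$ and $[\E_nA]\lesssim\gamma\ep^3$. Taylor's formula and Lemma \ref{l:comm} give, in the norm of operators $H^{-\nu}\to H^\nu$,
\[
\E_n\,e^{A^*}We^A=W+\tfrac12\E_n[[W,A^0],A^0]+O(\gamma\ep^3).
\]
The double commutator $[[W,e^{\pm\im\varphi}],e^{\mp\im\varphi}]$ is the multiplier $-\Delta_kw$. By \eqref{xi}, the right side is thus the multiplier $w+2\gamma\eta^2\Delta_kw$, up to $O(\gamma\ep^3)$. Conjugation by $S$ replaces $\eta$ by $\eta+\gamma k$, which produces $w+\gamma\cL w+O(\gamma^2)w$. Hence
\[
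\E_n\ip{h',Wh'}\le\ip{h,(w+\gamma\cL w)h}+O(\gamma\ep^3)\ip{h,Wh}.
\]
On the Fourier support of $h$ we have $|v|\ge\ep$, so Lemma \ref{l:w} finishes the proof.
\end{proof}

\begin{lemma}\label{l:H}
$H\lesssim\ep^{-9/8}(G+G_0)$.
\end{lemma}
\begin{proof}
Since $Sg_n=g_n$, the sequence $h_n$ solves
\begin{equation}\label{y}
y_{n+1}=Q\big(e^{A_n}Sy_n+(e^{A_n}-1)g_n+\cE_n\big).
\end{equation}
Let $n_*=\lceil\ep^{-17/8}/\gamma\rceil$, and consider any bounded adapted solution on $m\le n\le m+n_*$. By \eqref{coef}, $A+A^*$ and $\mathcal D_A(A+A^*)$ are multiplications by functions of size $O(\gamma^{1/2}\ell^{-1})$ and $O(\gamma\ell^{-2})$. By \eqref{Ag}, $\|e^{A^*}(e^A-1)g-Ag\|\lesssim\gamma\ep\Gamma$. Expanding the square, we get, up to the square of a negligible term,
\[
\|y_{n+1}\|^2\le\|y_n\|^2+b_n+O(\gamma)\big(\ep^3\|y_n\|^2+\ep\|y_n\|\Gamma_n+\Gamma_n^2\big),
\]
where $b_n=\ip{Sy_n,(A+A^*)Sy_n}+2\ip{Sy_n,Ag_n}$ satisfies
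\[
|b_n|\lesssim\gamma^{1/2}(\ep^3\|y_n\|^2+\|y_n\|\Gamma_n),\qquad |\E_nb_n|\lesssim\gamma\ep^3(\|y_n\|^2+\|y_n\|\Gamma_n).
\]
Let $Y=\max_n\|y_n\|_p$. Summing, and using \eqref{burk} with exponent $p/2$, we find
\[
Y^2\lesssim\|y_m\|_p^2+\ep^{-17/16}(\ep^3Y^2+YG)+\ep^{-17/8}(\ep^3Y^2+\ep YG+G^2).
\]
Consequently
\begin{equation}\label{Y}
Y\lesssim\|y_m\|_p+\ep^{-9/8}G .
\end{equation}

For $n<n_*$, take $m=0$ and use $\|h_0\|\le\ep^{-1}G_0$. For $n\ge n_*$, take $m=n-n_*$ and write $h_n=y_n+o_n$. Here $y$ solves \eqref{y} with $y_m=0$, while $o_{j+1}=Qe^{A_j}So_j$ with $o_m=h_m$. The first part is bounded by \eqref{Y}. For the second, Lemma \ref{l:kill} gives
\[
\E|o_n|_-^2\le C\fe^{-2}\exp(-c_0\ep^{-1/8}/2),
\]
and the proof of \eqref{Y} without source gives $\|o_n\|_{2p}\lesssim\fe^{-1}$. By H\"older's inequality, $\|\,|o_n|_-\|_p$ is negligible.
\end{proof}

The slow modes are driven mainly by $J_n:=\|P^1SF_n\|$, where $P^1$ is the projection on $\{|k|=1,\ |\eta|\le\ep\}$. The shear carries frequencies quickly through this set, which gives a gain on average in time.

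\begin{lemma}\label{l:J}
Let $n_b=\lceil\ep^{1/4}/\gamma\rceil$. For every interval $I$ of at most $n_b$ times,
\[
\Big\|\Big(\frac1{n_b}\sum_{n\in I}J_n^2\Big)^{1/2}\Big\|_p\lesssim\ep^{3/8}H+G .
\]
\end{lemma}
\begin{proof}
With $m=\min I$,
\[
SF_n=S^{n-m+1}F_m+\sum_{j=m}^{n-1}S^{n-j}\big((e^{A_j}-1)SF_j+\cE_j\big).
\]
Let $P'$ be the projection on $\{|k|=1,\ |\eta|\le2\ep^{1/4}\}$. Then $P^1S^i=P^1S^iP'$ for $0\le i\le n_b$. For $|k|=1$, the inequality $|\eta+i\gamma k|\le\ep$ holds for at most $3\ep/\gamma$ integers $i$. Therefore
\[
\frac1{n_b}\sum_{n\in I}\|P^1S^{n-m+1}F_m\|^2\lesssim\ep^{3/4}|h_m|_-^2 .
\]
By \eqref{Ag} and \eqref{PA}, the norm of $P'(e^{A_j}-1)SF_j$ is $O(\gamma^{1/2})(\ep^{1/4}|h_j|_-+\Gamma_j)$. The norm of its conditional mean is $O(\gamma)(\ep^{1/4}|h_j|_-+\Gamma_j)$. By \eqref{burk}, the sum over $j$ contributes $O(\ep^{1/8})(\ep^{1/4}H+G)$ in $L^p$ for each $n\in I$.
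\end{proof}

\begin{lemma}\label{l:G}
$G\lesssim G_0+\eta_0^{3/2}m_0+\ep^{11/8}H+\ep G$.
\end{lemma}
\begin{proof}
For $\mu=2^{-j}\ep\ge\eta_0$, $j\ge0$, let $P_\mu$ be the projection on $\{k=0,\ \mu/2<|\eta|\le\mu\}$. Then
\begin{equation}\label{slow}
P_\mu F_{n+1}=(1-2\gamma\eta^2)P_\mu F_n+d_n+P_\mu\cE_n,
\end{equation}
where $d_n:=P_\mu(e^{A_n}-1)SF_n+2\gamma\eta^2P_\mu F_n$. We claim that
\begin{equation}\label{d}
\|d_n\|\lesssim\gamma^{1/2}\mu(J_n+\ep|h_n|_-+\Gamma_n),\qquad \|\E_nd_n\|\lesssim\gamma\mu(\ep^2|h_n|_-+\ep\Gamma_n).
\end{equation}
We expand $e^A$, write $SF=Sh+g$, and use \eqref{Ag} and \eqref{PA}. At first order,
\[
\|P_\mu A^0Sh\|\lesssim\gamma^{1/2}\mu J,\quad \|P_\mu A^1Sh\|\lesssim\gamma^{1/2}\ep\mu|h|_-,\quad \|P_\mu(\E_nA)Sh\|\lesssim\gamma\ep^3\mu|h|_- .
\]
Also $P_\mu Ag=\gamma P_\mu\mathcal Zg=O(\gamma\ep\mu\Gamma)$, because $\mathcal Yg$ has zero mean in $\varphi$. The Taylor remainder starting at order $j=2$ or $3$ is $O(\gamma^{j/2})(\mu^j|h|_-+\mu^{j-1}\Gamma)$. The case $j=2$ gives the first bound in \eqref{d}.

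For the second bound, take $j=3$. The quadratic terms containing $A^1$ are $O(\gamma\ep)(\mu^2|h|_-+\mu\Gamma)$. Finally,
\[
\tfrac12\E_n(A^0)^2=\gamma\big(\E_n|\xi|^2+\operatorname{Re}(e^{-2\im\varphi}\E_n\xi^2)\big)\partial_X^2 .
\]
By \eqref{xi}, this term cancels $2\gamma\eta^2P_\mu F$ up to $O(\gamma\ep^3)(\mu^2|h|_-+\mu\Gamma)$. This proves \eqref{d}.

Now solve \eqref{slow} by Duhamel's formula, noting that $(1-2\gamma\eta^2)^2\le e^{-\gamma\mu^2}$ on the range of $P_\mu$. By Burkholder's inequality, the terms $d_j-\E_jd_j$ contribute
\[
\lesssim\Big\|\Big(\gamma\mu^2\sum_{j<n}e^{-\gamma\mu^2(n-1-j)}J_j^2\Big)^{1/2}\Big\|_p+\ep H+G\lesssim\ep^{3/8}H+G .
\]
For the last inequality we split the sum into blocks of length $n_b\le(\gamma\mu^2)^{-1}$ and used Lemma \ref{l:J}. The terms $\E_jd_j$ contribute $O(\mu^{-1})(\ep^2H+\ep G)$. As $\mu\le\ep$,
\[
\mu\|P_\mu F_n\|_p\lesssim G_0+\ep^{11/8}H+\ep G .
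\]
There are logarithmically many values of $\mu$. The remaining frequencies of $g_n$ satisfy $|\eta|\le\eta_0$ and contribute at most $C\eta_0^{3/2}\|F_n\|_{L^1}$ to $\Gamma_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cyl}]
Lemmas \ref{l:H} and \ref{l:G} give $G\lesssim G_0+\eta_0^{3/2}m_0+\ep^{1/4}G$, and the last term can be absorbed. Restoring the negligible terms, we obtain $H\lesssim\ep^{-3}(G_0+\ell^{-3/2}m_0)+\fe$. The claim follows from $\ip{F_n,\Psi}=\ip{h_n,\Psi}$.
\end{proof}

\section{A forced oscillator}\label{s:osc}
Let $\varrho_n\sim1$, $0\le n\le N$, be deterministic with $|\varrho_{n+1}-\varrho_n|\le C\theta^2$. Let $\zeta_n\in\C$ be $\cG_{n+1}$-measurable and satisfy, almost surely,
\begin{equation}\label{force}
|\zeta_n|\le R,\qquad |\E_n\zeta_n|\le\theta^{5/8},\qquad |\E_n\zeta_n^2|+\big|\E_n|\zeta_n|^2-\varrho_n\big|\le3T\theta^{1/4}.
\end{equation}
Let $f_0$ be a radial probability density with $|f_0|+|\nabla f_0|\le Ce^{-2|z|}$. Define the random density $f_{n+1}$ as the image of $f_n$ under
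\begin{equation}\label{osc}
z\mapsto cK(z)+s\zeta_n .
\end{equation}
Since $K$ preserves area and modulus, for $n\le N$ we have
\begin{equation}\label{apriori}
\|f_n\|_{L^\infty}\le Cc^{-2n}\le Ce^{2T},\qquad \ip{f_n,\ip{z}^j}\le C_j\theta^{-2j}.
\end{equation}
We call a function \emph{oscillatory} if its mean over every circle centered at $0$ vanishes. Examples are $K$, $K^2$, and $(\nabla\psi)(cK(\cdot))$ for radial $\psi$.

\begin{proposition}\label{p:osc}
The following hold uniformly in $n\le N$.
\begin{enumerate}
\item[(i)] $\|\int_{|z|>R}f_n\|_p\lesssim Te^{-R}$, and $\|\int_{|z|>R}\ip{z}^jf_n\|_p=O(\theta^\infty)$ for each $j$.
\item[(ii)] If $\psi\in C^1$ is oscillatory and $|\nabla\psi|\lesssim\ip{z}^j$ for a fixed $j$, then $\|\ip{f_n,\psi}\|_p\lesssim\theta^{13/20}$.
\item[(iii)] $\big\|\ip{f_n,|z|^2}-c^{2n}\ip{f_0,|z|^2}-s^2\sum_{j<n}c^{2(n-1-j)}\E_j|\zeta_j|^2\big\|_p\lesssim\theta^{11/40}$.
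\item[(iv)] Let $\psi$ be as in Theorem \ref{thm}, let $Z$ have density $f_0$, and let $\sigma^2=s^2\sum_{j<n}c^{2(n-1-j)}\varrho_j$. Then $\|\ip{f_n,\psi}-\E\psi(c^nZ+\sigma\cN)\|_p\lesssim T^2\theta^{1/4}$.
\end{enumerate}
\end{proposition}

The essential point is that $13/20>5/8$. We first transfer Proposition \ref{p:cyl} to the plane, and then control the mass near $0$ and near infinity. Set
\begin{gather*}
r_0:=\theta^{2/5},\qquad r_1:=\theta^{1/3},\qquad \fm(B):=\max_{n\le N}\Big\|\int_Bf_n\Big\|_p,\\
D_r:=\{|z|\le r\},\qquad U_r:=\{||z|-r|\le\ep r\}.
\end{gather*}

\begin{lemma}\label{l:mix}
If $\psi\in C^1$ is oscillatory and supported in $D_{2R}$, then
\begin{align*}
\|\ip{f_n,\psi}\|_p\lesssim{}&r_0\,\fm(D_{2r_0})\sup_{D_{2r_0}}|\nabla\psi|+\fe^{1/2}\sup|\nabla\psi|\\
&+\ep^{-11}\theta^{2/3}\sup_{r_0\le r\le3R}r^{-1/3}\big(\fm(U_r)+r^2e^{-2r}\big)\sup_{U_r}|\nabla\psi| .
\end{align*}
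\end{lemma}
\begin{proof}
On a circle of radius $r$, $|\psi|$ is at most $\pi r$ times the maximum of $|\nabla\psi|$ on that circle. Take a radial partition of unity with one piece supported in $D_{2r_0}$; this piece gives the first term. We choose the $O(\ep^{-4})$ other pieces $\chi_r$, $r_0\le r\le3R$, to be supported in $||z|^2-r^2|\le\ep^4r^2$ and smooth on that scale. Fix one of them and a time $n_1\le N$.

The map $z\mapsto cz+s\zeta$ is the time one map of $\dot z=-\theta_2z+\theta_1\zeta$, where $\theta_2=-\log c\sim\theta^2$ and $\theta_1=s\theta_2/(1-c)\sim\theta$. In the coordinates $z=\sqrt I e^{\im\varphi}$ we thus have $f_{n+1}=e^{B_n}[f_n(I,\varphi+I)]$, where
\[
B_n=-\theta_1\Big(\zeta_ne^{-\im\varphi}\big(\sqrt I\,\partial_I+\tfrac1{2\im\sqrt I}\partial_\varphi\big)+\text{c.c.}\Big)+2\theta_2(I\partial_I+1).
\]
Put
\[
\gamma=\Big(\frac{\theta_1^2r^2\varrho_{n_1}}2\Big)^{1/3},\quad X=\frac I\gamma,\quad X_0=\frac{r^2}\gamma,\quad \ell=\ep^4X_0,\quad \xi_n=-\Big(\frac2{\varrho_{n_1}}\Big)^{1/2}\zeta_n .
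\]
Then $\gamma\gtrsim\theta^{14/15}$ and $X_0\gtrsim\theta^{-2/15}$, and $\gamma,\ell$ lie in the ranges of Section \ref{s:cyl}. The Kerr map becomes $S$, and
\[
B_n=\gamma^{1/2}\Big(\xi_ne^{-\im\varphi}\big(\sqrt{X/X_0}\,\partial_X+\tfrac1{2\im\sqrt{XX_0}}\partial_\varphi\big)+\text{c.c.}\Big)+2\theta_2(X\partial_X+1).
\]

Let $\omega=1/\cosh((X-X_0)/\ell)$. Let $\chi$ be a cutoff on the scale $\ell/\ep$, equal to $1$ for $|X-X_0|\le\ell/\ep$ and to $0$ for $|X-X_0|\ge2\ell/\ep$. Define
\[
F_n:=\tfrac\gamma2e^{-(n_1-n)\gamma/\ell^2}\chi\omega f_n,\qquad n_0\le n\le n_1,\qquad n_0:=\max\big(0,\,n_1-\lceil\ell^2/(\ep\gamma)\rceil\big).
\]
On $|X-X_0|\le4\ell/\ep=4\ep^3X_0$, the operator $\omega B_n\omega^{-1}+\gamma\ell^{-2}$ has the form of $A_n$ and satisfies \eqref{coef}. Indeed,
\[
\omega\partial_X\omega^{-1}=\partial_X+\ell^{-1}\tanh((X-X_0)/\ell),\qquad \theta_2X_0/\gamma\sim\gamma=r^2/X_0\lesssim\ell^{-1}.
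\]
Cutting off the coefficients $a_i$ in $3\ell/\ep\le|X-X_0|\le4\ell/\ep$ defines $A_n$ on the whole cylinder. Condition \eqref{xi} follows from \eqref{force}, because $\theta^{5/8}\le\ep^3\gamma^{1/2}$ and $\varrho_n$ varies by $O(\theta^2\ell^2/(\ep\gamma))=O(\ep^7)$ on $[n_0,n_1]$.

One step moves $X$ by $O(\gamma^{1/2})$. Hence $\cE_n=F_{n+1}-e^{A_n}SF_n$ comes only from the displacement of $\chi$, and it is supported where $\omega\le2e^{-1/(2\ep)}$. By \eqref{apriori}, $\|F_n\|\le\fe^{-1}$ and $\|\cE_n\|\le\fe^3$. If $n_0>0$, the time weight gives $\|F_{n_0}\|\le\fe^3$; we then replace $F_{n_0}$ by $0$ and adjust $\cE_{n_0}$. If $n_0=0$, then
\[
\|\partial_XF_0\|\lesssim\gamma\ell^{-1/2}e^{-2r}\le\ell^{-3/2}r^2e^{-2r}.
\]
Since $dz=\frac\gamma2\,dX\,d\varphi$, we also have $m_0\le\fm(U_r)$.

Finally, $\ip{f_{n_1},\chi_r\psi}=\ip{F_{n_1},\Psi}$ for $\Psi=\chi_r\psi/\omega$, and $\|\Psi\|_{H^1}\lesssim\ell^{1/2}r\sup_{U_r}|\nabla\psi|$. Apply Proposition \ref{p:cyl}, use $r/\ell\sim\ep^{-4}\theta^{2/3}r^{-1/3}$, and sum over the pieces.
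\end{proof}

We next record the replacement inequality. For a radial $\psi$ and $n\le n_1\le N$, set
\[
\psi_n(z):=\E\psi(c^{n_1-n}z+\sigma_n\cN),\qquad \sigma_n^2:=s^2\sum_{n\le j<n_1}c^{2(n_1-1-j)}\varrho_j .
\]
These functions are radial, so $\psi_n(z)=\E\psi_{n+1}(cK(z)+s\sqrt{\varrho_n}\,\cN)$. On the other hand, $\ip{f_{n+1},\psi_{n+1}}=\ip{f_n,\psi_{n+1}(cK+s\zeta_n)}$. Expand both expressions to second order at $cK(z)$, subtract, and sum over $n_0\le n<n_1$. By \eqref{force} and \eqref{burk},
\begin{equation}\label{lind}
\begin{aligned}
\|\ip{f_{n_1},\psi}-\ip{f_{n_0},\psi_{n_0}}\|_p\lesssim{}&\theta\Big(\sum_n(e_{1,n}+\theta e_{2,n})^2\Big)^{1/2}\\
&+\theta^2\sum_n\big(\theta^{-3/8}e_{1,n}+T\theta^{1/4}e_{2,n}+\theta e_{3,n}\big)+O(\theta^\infty),
\end{aligned}
\end{equation}
where
\[
e_{1,n}=\|\ip{f_n,(\nabla\psi_{n+1})(cK)}\|_p,\qquad e_{j,n}=\Big\|\Big\langle f_n,\sup_{|z'|\le\theta R}|\nabla^j\psi_{n+1}|(cK+z')\Big\rangle\Big\|_p\ \ (j=2,3).
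\]
The last term in \eqref{lind} accounts for $\sqrt{\varrho_n}|\cN|>R$. It is valid whenever $|\nabla^j\psi|\le\theta^{-C}\ip{z}^C$ for $j\le3$.

\begin{lemma}\label{l:ball}
$\fm(D_r)\lesssim r$ for $r\ge r_1$.
\end{lemma}
\begin{proof}
Let $M=1+\sup_{r\ge r_1}\fm(D_r)/r<\infty$. Fix $r\in[r_1,1]$, and apply \eqref{lind} to $\psi=e^{-|z|^2/r^2}$ with $n_0=\max(0,n_1-\lceil\theta^{-2}\rceil)$. Here
\[
\psi_n=\frac{r^2}{b_n^2}\exp\Big(-\frac{c^{2(n_1-n)}|z|^2}{b_n^2}\Big),\qquad b_n^2=r^2+\sigma_n^2\sim r^2+\theta^2(n_1-n).
\]
We have $\ip{f_{n_0},\psi_{n_0}}\lesssim r^2$, since either $b_{n_0}\sim1$, or $n_0=0$ and $f_0$ is bounded.

Write $b=b_{n+1}$. A dyadic decomposition gives $e_{j,n}\lesssim Mr^2b^{-1-j}$ for $j=2,3$. For $e_{1,n}$, cut off the test function at $|z|\sim R$, at a cost $O(\theta^\infty)$, and use Lemma \ref{l:mix}. Since $b\ge r_1$,
\[
e_{1,n}\lesssim Mr^2b^{-4}\big(r_0r_1+\ep^{-11}\theta^{2/3}(r_0^{-1/3}r_1+b^{2/3})\big)\lesssim Mr_0r^2b^{-3}.
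\]
As $\theta^2\sum_nb_n^{-j}\lesssim r^{2-j}$ for $j>2$, we conclude that
\[
\fm(D_r)\lesssim r^2+M\big(r_0+\theta^{-3/8}r_0r+T\theta^{1/4}r+\theta\big)\lesssim r^2+\theta^{1/40}Mr .
\]
Hence $M\lesssim1+\theta^{1/40}M$, and so $M\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:osc}]
Define a radial function $\Phi$ by $\Phi(0)=1$ and $\Phi'(r)=\chi(r-R)\sinh r$. Here $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $\Phi\sim e^{\min(|z|,R)}$ and $|\nabla^j\Phi|\le C_j\Phi$. Let $Y=\max_{n\le N}\|\ip{f_n,\Phi}\|_p$, so $1\le Y<\infty$. By Lemmas \ref{l:mix} and \ref{l:ball}, every oscillatory $\psi$ supported in $D_{2R}$ with $|\nabla\psi|\lesssim\Phi$ satisfies
\begin{equation}\label{mixY}
\|\ip{f_n,\psi}\|_p\lesssim\ep^{-11}\theta^{2/3}Y .
\end{equation}
Taylor's formula at $K(z)$ gives, with $r=|z|$,
\[
\Phi(cK+s\zeta_n)-\Phi=s\zeta_n\cdot(\nabla\Phi)(K)-(1-c)r\Phi'(r)+\tfrac12s^2(\nabla^2\Phi)(K)[\zeta_n,\zeta_n]+O(\theta^3)\Phi .
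\]
The eigenvalues $\Phi''$ and $\Phi'/r$ of $\nabla^2\Phi$ are at most $1+\Phi'$. So the second and third terms on the right together have conditional mean at most
\[
\theta^2\big(C(1+\Phi')-r\Phi'/3\big)\le C'\theta^2 ,
\]
and their size is $O(\theta^2)\Phi$. Integrate against $f_n$ and sum over $n$. Using \eqref{burk}, and \eqref{mixY} for $(\nabla\Phi)(K)$, we obtain
\[
Y\lesssim T+T\theta^{-3/8}\ep^{-11}\theta^{2/3}Y+T\theta Y .
\]
Therefore $Y\lesssim T$. This gives the first part of (i). The second part follows from \eqref{apriori} and the Cauchy--Schwarz inequality. Part (ii) follows from (i) and \eqref{mixY} after a radial cutoff, because $\ep^{-11}\theta^{2/3}T\le\theta^{13/20}$.

For (iii), iterate the identity
\[
\ip{f_{n+1},|z|^2}=c^2\ip{f_n,|z|^2}+s^2|\zeta_n|^2+2cs\operatorname{Re}\big(\bar\zeta_n\ip{f_n,K}\big).
\]
By (ii) and \eqref{burk}, the error is $O(\theta+\theta^{13/20}+\theta^{5/8+13/20-1})=O(\theta^{11/40})$.

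For (iv), part (ii) allows us to replace $\psi$ by its average over rotations. Then use \eqref{lind} with $n_0=0$. We have $e_{1,n}\lesssim\theta^{13/20}$ by (ii), and $e_{2,n},e_{3,n}\lesssim1$ by (i).
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{s:proof}
Write $\rho_\pm[t,x]:=\rho_\pm(\theta^2t,\theta^2x)$. By \eqref{tel},
\begin{equation}\label{disc}
\rho_\pm[t+1,x\pm1]=c^2\rho_\pm[t,x]+s^2\rho_\mp[t,x]+O(\theta^4).
\end{equation}
Let $\mu_\pm(t,x)$ be the conditional law of $u_\pm(t,x)$ given all initial values except $u_\pm(0,x\mp t)$.

Consider a right-moving ray $\{(n,a+n)\}_{n\ge0}$; left-moving rays are treated symmetrically. Set
\[
\zeta_n:=\im K(u_-(n,a+n)),\qquad \varrho_n:=\rho_-[n,a+n],\qquad f_0:=f^0_+(\theta^2a,\cdot).
\]
Let $\cG_n$ be generated by $u_+(0,x)$, $x>a$, and $u_-(0,x)$, $x<a+2n$.

\begin{lemma}\label{l:causal}
The variable $\zeta_n$ is $\cG_{n+1}$-measurable, and the law of $u_-(n,a+n)$ given $\cG_n$ is $\mu_-(n,a+n)$. Moreover, $\mu_+(n,a+n)$ has the density $f_n$ defined by \eqref{osc}.
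\end{lemma}
\begin{proof}
By \eqref{walk} and induction, $u_-(n,a+n)$ depends only on the data in $[a,a+2n]$, and it does not depend on $u_+(0,a)$. Among the values on which it depends, only $u_-(0,a+2n)$ is not $\cG_n$-measurable, and this value is independent of $\cG_n$. This proves the first two claims. Along the ray, $u_+$ evolves by \eqref{osc}, and no $\zeta_n$ depends on $u_+(0,a)$. This proves the last claim.
\end{proof}

We say that a probability measure $\mu$ is \emph{regular at $(t,x,\pm)$} if
\begin{equation}\label{reg}
\begin{gathered}
\Big|\int_{D_R}K\,d\mu\Big|\le\theta^{5/8},\qquad \Big|\int_{D_R}K^2d\mu\Big|\le\theta^{1/4},\qquad \mu(\C\setminus D_R)\le e^{-R/2},\\
\Big|\int_{D_R}|z|^2d\mu-\rho_\pm[t,x]\Big|\le\theta^{1/4}(1+\theta^2t).
\end{gathered}
\end{equation}
We modify the forcing so that \eqref{force} always holds. If $\mu_-(n,a+n)$ is regular at $(n,a+n,-)$, put $\tilde\zeta_n=\zeta_n1_{\{|\zeta_n|\le R\}}$. Otherwise, let $\tilde\zeta_n$ be an independent auxiliary variable, uniform on the circle of radius $\sqrt{\varrho_n}$. We add the $n$-th auxiliary variable to $\cG_j$ for $j>n$. The choice between the two cases is $\cG_n$-measurable. So by Lemma \ref{l:causal}, $\tilde\zeta_n$ satisfies \eqref{force}. Let $\tilde\mu_+(n,a+n)$ be the measure obtained from $f_0$ with this forcing, and define $\tilde\mu_-$ in the same way.

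\begin{lemma}\label{l:reg}
Uniformly in $t\le N$ and $x$, the measure $\tilde\mu_\pm(t,x)$ is regular at $(t,x,\pm)$ with probability $1-O(\theta^\infty)$.
\end{lemma}
\begin{proof}
The first three conditions follow from Proposition \ref{p:osc} (i), (ii) and Markov's inequality, since $p$ is arbitrary. For the fourth, compare Proposition \ref{p:osc} (iii) with the iterate of \eqref{disc}. With probability $1-O(\theta^\infty)$, the left side of that condition is at most
\[
\theta^{1/4}\big(\tfrac12+b_t\big),\qquad b_t:=s^2\sum_{j<t}c^{2(t-1-j)}(1+\theta^2j).
\]
Since $b_0=0$, $b_{t+1}=c^2b_t+s^2(1+\theta^2t)$ and $s\le\theta$, we have $b_t\le\theta^2t$.
\end{proof}

\begin{proposition}\label{p:equal}
Uniformly in $t_0\le N$ and $x_0$, we have $\mu_\pm(t_0,x_0)=\tilde\mu_\pm(t_0,x_0)$ with probability $1-O(\theta^\infty)$.
\end{proposition}
\begin{proof}
By the definition of a conditional law, the probability that $\mu_\pm(t,x)$ is regular and $|u_\pm(t,x)|>R$ is at most $e^{-R/2}$. The cone $\{t\ge0,\ |x-x_0|\le t_0-t\}$ has at most $\theta^{-5}$ points. By Lemma \ref{l:reg} and a union bound, the following hold at all its points and for both signs, with probability $1-O(\theta^\infty)$:
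\begin{enumerate}
\item[(a)] $\tilde\mu_\pm(t,x)$ is regular;
\item[(b)] if $\mu_\pm(t,x)$ is regular, then $|u_\pm(t,x)|\le R$.
\end{enumerate}
On this event we show $\mu_\pm=\tilde\mu_\pm$ in the cone by induction on $t$. For $t=0$ it holds by definition. Suppose it holds before time $t$. Then, by (a) and (b), at all earlier points of the cone $\mu_\pm$ is regular and $|u_\pm|\le R$. Hence $\tilde\zeta_n=\zeta_n$ for $n<t$ along every ray through a point of the cone at time $t$. Lemma \ref{l:causal} gives the claim at time $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
We treat the sign $+$. Conservation of intensity and finite speed of propagation give
\[
|u_+(t,x)|^2\le\sum_{|x'-x|\le t}|u(0,x')|^2 .
\]
So every moment of $\ip{\mu_+(t,x),\psi}$ is bounded by a power of $1/\theta$, and the exceptional event of Proposition \ref{p:equal} contributes $O(\theta^\infty)$. Proposition \ref{p:osc} (iv) yields
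\[
\|\ip{\mu_+(t,x),\psi}-\E\psi(c^tZ+\sigma\cN)\|_2\lesssim T^2\theta^{1/4}.
\]
Here $c^t=e^{-\theta^2t/2}+O(\theta^2)$. By \eqref{disc}, $\sigma^2=\rho_+[t,x]-c^{2t}\rho_+[0,x-t]+O(\theta^2)$. Comparing with \eqref{OU}, we get
\begin{equation}\label{quenched}
\|\ip{\mu_+(t,x),\psi}-\ip{f_+(\theta^2t,\theta^2x,\cdot),\psi}\|_2\le C\theta^{1/5}.
\end{equation}
Taking the expectation proves \eqref{main1}.

Next, let $d_x=\psi(u_+(t,x))-\ip{\mu_+(t,x),\psi}$. Its integral over $u_+(0,x-t)$ is zero, while $d_{x'}$ does not depend on $u_+(0,x-t)$ for $x'>x$. Hence the $d_x$ are orthogonal. Applying \eqref{main1} to a multiple of $\ip{z}^{2q}$ shows that $\E|d_x|^2\le C$. Together with \eqref{quenched}, this proves \eqref{main2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The data $f^0_\pm(y/L,\cdot)$ are admissible uniformly in $L\ge1$, and $t\le N$ for small $\theta$. Let $\rho_\pm$ be the corresponding solution of \eqref{tel}. Let $V$ be the process on $\{+1,-1\}$ that starts at $\pm1$ and changes sign at rate one. Kac's formula \cite{Kac} reads
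\[
\rho_\pm(L^2\tau,Ly)=\E\,\rho^0_{V(L^2\tau)}\Big(y-\frac1L\int_0^{L^2\tau}V\Big).
\]
By the central limit theorem for this Markov chain, $(V(L^2\tau),L^{-1}\int_0^{L^2\tau}V)$ converges in law to a uniform sign and an independent centered Gaussian of variance $\tau$. We apply this to $\rho^0_\pm$ and to their derivatives. Locally uniformly in $\tau>0$ and $y$,
\[
\rho_\pm(L^2\tau,Ly)\to\Theta(\tau,y),\qquad L(\partial_y\rho_\pm)(L^2\tau,Ly)\to\partial_y\Theta(\tau,y),
\]
and the left sides are uniformly bounded. Now (i) follows from \eqref{OU} and \eqref{main1}, and (ii) follows from \eqref{main2}.

The current $j=\rho_+-\rho_-$ solves $\partial_\tau j+2j=-\partial_y(\rho_++\rho_-)$. By Duhamel's formula and dominated convergence, $Lj(L^2\tau,Ly)\to-\partial_y\Theta(\tau,y)$ locally uniformly. Since $L\theta^{1/5}\to0$, estimate \eqref{main1} gives (iii).
\end{proof}

\end{document}
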